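\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\mni}{\medskip\noindent}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mc}{\mathcal}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}

\title{Weak Approximation for Hypersurfaces in the Tsen--Lang Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a function field of transcendence degree $r\geq 3$ over an algebraically closed field of characteristic $0$. By the Tsen--Lang theorem, a hypersurface of degree $d$ in $\PP^n_K$ has a rational point if $n\geq d^r$. Under the same inequality, for every smooth hypersurface of degree $d\geq 4r3^r$, we prove that the rational points are Zariski dense and satisfy weak approximation at the places of good reduction. The bound on $n$ is sharp. At arbitrary places, the closure of the rational points is a union of $R$-equivalence classes. The proof replaces very free curves by positive maps from $\PP^r$, and it replaces combs by cones over joins of Galois orbits.
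\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

\mni
Over a base of higher dimension, approximation takes place along divisors. We first fix the terminology. Readers who know it can begin at Theorem \ref{thm-WA}.

\mni
Let $k$ be an algebraically closed field of characteristic $0$, and let $K/k$ be finitely generated of transcendence degree $r$. A \textbf{place} of $K$ is a discrete valuation $v$, trivial on $k$, whose residue field has transcendence degree $r-1$. Thus $v$ is the order of vanishing along a prime divisor on some normal model of $K$. Denote the completion by $K_v$.

\mni
A smooth hypersurface $X\subset\PP^n_K$ has \textbf{good reduction} at $v$ if $X_{K_v}$ is the generic fiber of a smooth hypersurface over the valuation ring of $K_v$. It satisfies \textbf{weak approximation} at a finite set $\Sigma$ of places if $X(K)$ is dense in $\prod_{v\in\Sigma}X(K_v)$. Finally, \textbf{$R$-equivalence} on the points of $X$ over a field $L$ is the equivalence relation generated by $f(0)\sim f(\infty)$ for $L$-morphisms $f:\PP^1_L\to X_L$.

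\subsection{Weak Approximation over Bases of Higher Dimension}

\begin{thm}[Weak Approximation in the Tsen--Lang Range]\label{thm-WA}
Let $r\geq3$ and $d\geq 4r3^r$. If $n\geq d^r$, then for every smooth hypersurface $X\subset\PP^n_K$ of degree $d$, the set $X(K)$ is Zariski dense, and $X$ satisfies weak approximation at every finite set of places of good reduction.
\end{thm}

\mni
There is no generality hypothesis on $X$, and no hypothesis on its degenerate fibers. The inequality $n\geq d^r$ is the one that produces a single rational point.

\begin{thm}[Tsen--Lang Theorem]\cite{Lang}, \cite{Greenberg}\label{thm-TL}
Forms of degrees $d_1,\dots,d_s$ in $n+1$ variables over $K$, or over $K_v$, have a nontrivial common zero if $n\geq d_1^r+\dots+d_s^r$.
\end{thm}

\begin{prop}[Sharpness]\label{prop-sharp}
If $2\leq n<d^r$, then some smooth hypersurface of degree $d$ in $\PP^n$ over $k(t_1,\dots,t_r)$ has no rational point and fails weak approximation at a place of good reduction.
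\end{prop}

\mni
For $r=1$, the smooth hypersurfaces in the Tsen--Lang range are the Fano ones, and these are rationally connected. Zariski density is then due to Koll\'ar, Miyaoka and Mori, \cite{KMM}. Weak approximation at places of good reduction is due to Hassett and Tschinkel, \cite{HT}. Starr, Tian and Zong prove it at places of (strong) potentially good reduction for complete intersections of Fano index $\geq2$ in characteristic larger than the degrees, \cite{STZ}. Their comparison of weak approximation with Tsen's theorem is the starting point of this paper. Over complex curves, weak approximation is now known at all places; see \cite{Wu} and the references there.

\mni
For $r=2$, the inequality $n\geq d^2$ is explained by the rational simple connectedness of de Jong and Starr, \cite{dJS}, which gives a geometric proof that rational points exist, \cite{dJHS}. For $r\geq3$, we know no earlier density theorem that covers the Tsen--Lang range in any degree $d\geq4$.

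\subsection{$R$-Equivalence and Places of Bad Reduction}

\mni
The main result allows every degree $d\geq 3$ and every place. Its hypothesis is
\begin{equation}\label{eq-ineq}
r\geq 3,\qquad d\geq 3,\qquad n\geq\max\left(d^r,\ 4r3^rd^{r-1}\right).
\end{equation}

\begin{thm}[Approximation within $R$-Equivalence Classes]\label{thm-R}
Assume \eqref{eq-ineq}. Let $X\subset\PP^n_K$ be a smooth hypersurface of degree $d$, let $y\in X(K)$, and let $\Sigma$ be any finite set of places. If $y_v\in X(K_v)$ is $R$-equivalent to $y$ for every $v\in\Sigma$, then $(y_v)_{v\in\Sigma}$ lies in the closure of $X(K)$.
\end{thm}

\mni
For curves, the corresponding theorem is due to Roth and Starr, \cite{RS}.

\begin{cor}[Good Places and All Places]\label{cor-all}
Assume \eqref{eq-ineq}. Then $X(K)$ is Zariski dense, and weak approximation holds at every finite set of places of good reduction. If also $n\geq d^r+2\sum_{j=1}^{d-1}j^r$, then it holds at every finite set of places.
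\end{cor}

\mni
Every finite subset of a smooth Fano hypersurface lies on a rational curve. Constant families give the analogue in dimension $r$.

\begin{cor}[Interpolation by Unirational $r$-Folds]\label{cor-interp}
Assume \eqref{eq-ineq}, and let $X\subset\PP^n_k$ be a smooth hypersurface of degree $d$. Every closed subset of $X$ of dimension $<r$ lies in the closure of the image of a rational map $\PP^r\dashrightarrow X$.
\end{cor}

\begin{prob}
Does Theorem \ref{thm-WA} hold without the lower bound on $d$? Does it hold at all places of bad reduction, or in characteristic $p>d$? The methods here do not settle these cases.
\end{prob}

\subsection{Positive Maps from Projective Space}

\mni
Let $F$ be an equation of $X$. Let $Z$ be a product of projective spaces, and let $b=(b_i)$ be a multidegree. A \textbf{solution} on $Z$ of degree $b$ is a tuple $x\in H^0(Z,\OO(b))^{n+1}$ with $F(x)=0$. Write
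$$
D_x(h)=\sum_{i=0}^n\partial_iF(x)\,h_i.
$$
An integer also denotes the multidegree with all entries equal to it.

\begin{defn}
For $0\leq c\leq\min b_i$, a solution $x$ is \textbf{$c$-positive} if the map
$$
D_x:H^0(Z,\OO(b-c))^{n+1}\to H^0(Z,\OO(db-c))
$$
is surjective.
\end{defn}

\mni
On $\PP^1$, a $2$-positive solution is a very free curve. On surfaces, the notion is close to the twisting surfaces of \cite{dJS} and \cite{dJHS}.

\begin{thm}[Positive $r$-Folds through Every Point]\label{thm-pos}
Assume \eqref{eq-ineq}, and let $X$ be a smooth hypersurface of degree $d$ in $\PP^n$ over an algebraically closed field of characteristic $0$. For every $c$, every point of $X$ lies in the image of a $c$-positive solution on $\PP^r$.
\end{thm}

\mni
The passage from a general point to every point uses the following recent theorem. It is applied only once, in Section \ref{sec-pointed}.

\begin{thm}\cite{VF}\label{thm-VF}
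Let $U$ be a smooth, connected, quasi-projective variety over an algebraically closed field of characteristic $0$. If there is a very free morphism $\PP^1\to U$, then every point of $U$ lies in the image of one.
\end{thm}

\mni
We also use the following results of Koll\'ar.

\begin{thm}\cite{K99}, \cite[Theorems 2 and 23]{K04}\label{thm-K}
Let $Y$ be a smooth, projective, geometrically rationally connected $K_v$-variety. The $R$-equivalence classes in $Y(K_v)$ are open. Two distinct points of one class are the images of $0$ and $\infty$ under a very free $K_v$-morphism $\PP^1\to Y$. If $Y$ has a smooth, proper model, then reduction is bijective on $R$-equivalence classes.
\end{thm}

\begin{rmk}
The proof of Theorem \ref{thm-R} follows the plan of comb smoothing. Section \ref{sec-irr} treats solutions in dimension $<r$, where there are variables to spare. Sections \ref{sec-pos} and \ref{sec-pointed} prove Theorem \ref{thm-pos}. The sharp inequality $n\geq d^r$ is needed in Lemma \ref{lem-last}. The resulting $r$-folds are defined only over $\ol K$. Section \ref{sec-cone} assembles them into a cone defined over $K$ with vertex $y$. For $r=1$, this is Koll\'ar's comb with contracted handle and conjugate teeth, \cite{K99}. Section \ref{sec-smooth} smooths a thickening of the cone by Newton's method, with bounded poles along the base.
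\end{rmk}

\section{Solutions in Dimension Less Than $r$}\label{sec-irr}

\mni
In Sections \ref{sec-irr}--\ref{sec-pointed}, the ground field $\Omega$ is algebraically closed of characteristic $0$, the form $F$ is nonsingular, and \eqref{eq-ineq} holds. For a graded algebra $A$, let $V(A)$ be the scheme of $x\in A_1^{n+1}$ with $F(x)=0$ in $A_d$.

\begin{lem}\label{lem-basic}
Let $x$ be a $c$-positive solution on $Z$, where $\dim Z\leq r$.
\begin{enumerate}
\item[(i)] The solution $x$ has no base point, it is $c'$-positive for $0\leq c'\leq c$, and its restrictions to products of linear subspaces are $c$-positive.
\item[(ii)] If an ideal $I$ is generated in multidegrees $\leq c$, then $D_x(I_b^{n+1})=I_{db}$. Reduction of solutions modulo $I$ is a morphism that is smooth at $x$.
\item[(iii)] Let $c>r$. Raising the coordinates of the $i^{\text{th}}$ factor to the power $q_i$ pulls $x$ back to a $(c-r)\min q_i$-positive solution. If $Z=\PP^m$, then multiplication of binary forms, $\PP^i\times\PP^{m-i}\to\PP^m$, pulls $x$ back to a $(c-r)$-positive solution.
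\end{enumerate}
\end{lem}

\begin{proof}
Positivity says that the ideal of the $\partial_iF(x)$ contains all forms of degree $db-c$. This gives (i) and the first part of (ii). The second part is the relative Jacobian criterion. For (iii), a monomial on $\PP^m$ of degree $\geq(m+1)q$ is divisible by the $q^{\text{th}}$ power of a variable. Hence each monomial of degree $qr+q(db-c)$ is a multiple of the pullback of a monomial of degree $db-c$. Likewise $\OO(r,r)$ is $0$-regular with respect to $\OO(1,1)$. Thus forms of bidegree $db-c+r$ are generated by the pullbacks of forms of degree $db-c$.
\end{proof}

\mni
For $\alpha\in A_d^*$, put $F_\alpha(x)=\alpha(F(x))$. Let $\rho(\alpha)$ be the codimension in $A_1^{n+1}$ of the critical locus of $F_\alpha$. That locus is a cone, so $\rho(\alpha)$ is at least the dimension of any linear subspace meeting it only at $0$.

\begin{lem}\label{lem-small}
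Let $A$ be generated in degree $1$. Then $\rho(\alpha)\geq n+1$ for $\alpha\neq0$. If $T\subset A_d^*$ is a subspace with $2\dim T\leq n$, then the $F_\alpha$, $\alpha\in T$, define an integral scheme of codimension $\dim T$. If $A_{d-1}$ and $A_d$ have dimension $\leq n/2$, then the $\partial_iF(x)$ span $A_{d-1}$ for general $x\in V(A)$.
\end{lem}

\begin{proof}
Choose $\lambda\in A_1$ with $\alpha(\lambda^d)\neq0$. The restriction of $F_\alpha$ to $\lambda\cdot\Omega^{n+1}$ is a nonzero multiple of $F$, so $\rho(\alpha)\geq n+1$. Hence the differentials of a basis of $T$ are dependent only in codimension $\geq n+2-\dim T\geq\dim T+2$. The zero scheme is therefore a normal complete intersection. It is a cone, so it is integral.

Similarly, for $0\neq\beta\in A_{d-1}^*$, the equations $\beta(\partial_iF(x))=0$ define a cone of codimension $n+1$. The union of these cones has codimension $\geq n+2-\dim A_{d-1}>\dim A_d$.
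\end{proof}

\mni
Let $\tau_0,\dots,\tau_m$ be coordinates on $\PP^m$, and let $o=(1,0,\dots,0)$. The \textbf{corner} of $\PP^m$ is the divisor $\tau_1\cdots\tau_m=0$. In the next result the number of equations is unbounded. As in \cite{BV}, irreducibility is deduced from a point count in the manner of Birch, \cite{Birch}.

\begin{prop}\label{prop-irr}
\textup{(i)} If $i+j<r$, the solutions of bidegree $(b,b)$ on $\PP^i\times\PP^j$ form an irreducible scheme.

\noindent
\textup{(ii)} Let $m\leq r$, and let $y\neq0$ be a zero of $F$. For large $b$, the solutions of degree $b$ on the corner of $\PP^m$ with $x(o)=y$ form an irreducible scheme.
\end{prop}

\begin{proof}
Let $A$ be the homogeneous coordinate ring for $\OO(b)$ in either case.

\mni
\emph{Step 1. For every $l$,}
\begin{equation}\label{eq-rank}
\dim\{\alpha\in A_d^*:\rho(\alpha)\leq l\}\leq l/4.
\end{equation}
Put $\Delta_m=\{1\geq a_1\geq\dots\geq a_m\geq0\}$. Let $P$ be $b\Delta_i\times b\Delta_j$ in case (i), and the union of the facets of $b\Delta_m$ through $0$ in case (ii). The lattice points of $eP$ index the monomial basis of $A_e$. Let $\psi$ be the convex function that is affine on each unit cube and equals $\sum a_i^2$ at lattice points. Rescale the monomial $a\in eP$ by $s^{e\psi(a/e)}$. This gives a family of algebras over the $s$-line with fiber $A$ for $s\neq0$. Both the critical loci and the sets in \eqref{eq-rank} are closed cones in this family. By semicontinuity, it suffices to prove \eqref{eq-rank} at $s=0$.

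Call the intersection of a face of $P$ with a closed unit cube a cell. Each cell is a product of unimodular simplices, so its monomials span a subalgebra generated in degree $1$. At $s=0$, the product of $a\in eP$ and $a'\in e'P$ vanishes unless $a/e$ and $a'/e'$ lie in a common cell.

Suppose that $\alpha$ is nonzero on exactly $N$ monomials $a$. A half-open unit cube contains at most $rd^{r-1}$ of the points $a/d$. So we can choose at least $N/(r3^rd^{r-1})$ occupied cubes $Q$ whose positions are congruent modulo $3$. For each, choose $\lambda_Q\in A_1$ supported on a cell in $\ol Q$ with $\alpha(\lambda_Q^d)\neq0$. Distinct $\lambda_Q$ have product zero, so
$$
F_\alpha\Big(\sum\lambda_Qz_Q\Big)=\sum\alpha(\lambda_Q^d)F(z_Q),\qquad z_Q\in\Omega^{n+1}.
$$
This form is nonsingular. By \eqref{eq-ineq}, $\rho(\alpha)\geq4N$. This proves \eqref{eq-rank}.

\mni
\emph{Step 2. In case (ii), let $h_0=8(d-1)^r$. If $b$ is large and $\rho(\alpha)\leq8(n+1)$, then $\alpha$ factors through restriction to a subscheme of $\PP^m$ of length $\leq h_0$.}

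Regard $\alpha$ as a functional on forms of degree $db$ on $\PP^m$. This does not change $\rho(\alpha)$. Let $I$ be its annihilator ideal, and let $h(e)$ be the codimension of $I_e$. Then $h(b)=h((d-1)b)$. A tuple $x$ is critical exactly when all $\partial_iF(x)$ lie in $I$.

In general coordinates, the initial ideal of $I$ is strongly stable, \cite[\S15.9]{Eis}. Set the smallest variable equal to $1$. The exponents of the $h(b)$ standard monomials of degree $(d-1)b$ then form a set closed under decreasing an entry. Thus at least $h(b)/(d-1)^m$ monomials of degree $b$ have standard $(d-1)^{\text{st}}$ power. Let $G$ be their span. For $0\neq x\in G^{n+1}$, some $\partial_iF$ is nonzero at the leading coefficient of $x$. So some $\partial_iF(x)$ has a standard leading monomial, and $x$ is not critical. Therefore $\rho(\alpha)\geq(n+1)\dim G$, and $h(b)\leq h_0$.

By Macaulay's theorem, $h(e)$ is nonincreasing for $e\geq b$. Thus $h(e)=h(e+1)$ for some $e$ between $b$ and $b+h_0$. By Gotzmann's theorems, \cite[\S4.3]{BH}, the ideal generated by $I_e$ agrees in degrees $\geq e$ with the ideal of a scheme of length $h(e)$. This proves the claim. For large $b$, the smallest such scheme is unique.

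\mni
\emph{Step 3. The point count.}
Fix $b$ and spread out over a finitely generated ring. Steps 1 and 2, and the bound $\rho(\alpha)\geq n+1$, remain valid at the geometric points of a dense open subset. It suffices to prove geometric irreducibility over the finite fields arising in this way. Let $\FF_q$ be a large one, with nontrivial additive character $\chi$.

Suppose that the degree-$d$ part of a polynomial $f$ of degree $d$ has critical locus of codimension $\geq l$. It is then nonsingular on a general $l$-dimensional subspace. By Deligne's estimate on the cosets of this subspace, \cite[Th\'eor\`eme 8.4]{Del}, the mean of $\chi(f)$ is $O(q^{-l/2})$. Let $S(\alpha)$ be the mean of $\chi(F_\alpha)$. By \eqref{eq-rank},
\begin{equation}\label{eq-sum}
\sum_{\alpha\neq0}|S(\alpha)|=O(q^{-1/4}).
\end{equation}
Orthogonality gives $\#V(A)(\FF_q)\sim q^\delta$, where $\delta=(n+1)\dim A_1-\dim A_d$. Every component has dimension $\geq\delta$. So (i) follows from the Lang--Weil estimate.

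For (ii), let $S_y(\alpha)$ be the mean of $\chi(F_\alpha)$ over the tuples with $x(o)=y$. Restriction of a form to a hyperplane lowers the codimension of its critical locus by at most $2$. So $S_y(\alpha)=O(q^{n+1-\rho(\alpha)/2})$. By \eqref{eq-rank}, the $\alpha$ with $\rho(\alpha)>8(n+1)$ contribute $O(q^{-n-1})$ in total.

By Step 2, any other $\alpha$ is a sum $\alpha_o+\alpha'$ over $\FF_q$, where $\alpha_o$ is supported at $o$ and $\alpha'$ has finite support away from $o$. For large $b$, the jets of $x$ along the two supports are independent. As $F$ is smooth at $y$, the jet of $F(x)$ at $o$ is equidistributed in the maximal ideal. Thus $S_y(\alpha)=0$ unless $\alpha_o$ is a multiple of evaluation at $o$. In that case $\alpha'\in A_d^*$ and $S_y(\alpha)=S(\alpha')$. Now \eqref{eq-sum} gives $\sum_\alpha S_y(\alpha)\sim q$, so the scheme in (ii) has $\sim q^{\delta-n}$ points. Its components have dimension $\geq\delta-n$, because the equation at $o$ holds automatically. Hence it is irreducible.
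\end{proof}

\section{Positive Solutions on Projective Space}\label{sec-pos}

\mni
We view $\PP^r$ as the $r^{\text{th}}$ symmetric power of $\PP^1$, and degenerate $\PP^1$ to many lines through one point. The components of the limit are Segre varieties. We begin with a single component.

\mni
Let $Z$ be a product of projective spaces with $1\leq\dim Z\leq r$, and let $R$ be its Segre coordinate ring. Let $u\in R_1$ be a product of nonzero linear forms, one from each factor. Put $\ol R=R/(u)$ and $\Gamma=\{u=0\}$. Since $\dim\ol R_e\leq r(e+1)^{r-1}$, Lemma \ref{lem-small} applies to $\ol R$. Let $\bar x$ be the geometric generic point of $V(\ol R)$. After choosing a lift of $\bar x$, the fiber of $V(R)$ over it is
$$
Y=\{w\in\Aff^{n+1}:F(\bar x+uw)=0\}.
$$

\begin{lem}\label{lem-last}
The scheme $Y$ is integral, and its general point is a $1$-positive solution. Every linear form that is constant on $Y$ equals $w\mapsto\beta(D_{\bar x}w)$ for some $\beta\in\ol R_{d-1}^*$.
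\end{lem}

\begin{proof}
Choose a linear splitting $R_{d-1}=\bigoplus_{j=1}^du^{j-1}\ol R_{d-j}$. The $j^{\text{th}}$ component of $F(\bar x+uw)/u$ has degree $\leq j$ in $w$. Homogenizing it to degree $j$ defines $\ol Y\subset\PP^{n+1}$, of expected dimension
$$
n+1-\dim R_{d-1}\geq n+1-d^r\geq1.
$$
The section at infinity is defined by the equation $F(\bar x+uw)=0$ in the polynomial ring $\ol R[u]$. So each point of $\ol Y$ gives a solution $x$ in $R^+=R$ or in $R^+=\ol R[u]$.

We claim that if $x$ has no base point on $\operatorname{Proj}R^+$, then the $\partial_iF(x)$ span $R^+_{d-1}$. Put $B=R^+/(\partial_iF(x))$. By Lemma \ref{lem-small}, $(B/uB)_{d-1}=0$. Suppose that $u\phi=D_xh$, with $\phi$ of degree $d-1$. Then $h$ modulo $u$ is tangent to $V(\ol R)$. By generic smoothness, this vector lifts to $h'$ with $D_xh'=0$. Thus $h-h'=uz$ for a constant vector $z$, and $\phi=D_xz$. Hence $u:B_{d-1}\to B_d$ is injective. The ideal of $B$ in a polynomial ring is generated in degrees $\leq d-1$, since the Segre relations are quadratic. By the criterion of Bayer and Stillman, \cite[Theorem 1.10]{BS}, this ideal is $(d-1)$-regular. As $B$ has finite length, $B_{d-1}=0$. This proves the claim. At such points, $\ol Y$ and its section at infinity are smooth of the expected dimension.

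There are no base points on $\Gamma$. A base point $p\notin\Gamma$ determines $w$, so the remaining points of $\ol Y$ form a set of dimension $\leq r$. If $Z\neq(\PP^1)^r$, then $\dim R_{d-1}\leq d^{r-1}(d+1)/2$, and the expected dimension of $\ol Y$ is at least $r+2$.

If $Z=(\PP^1)^r$, we show that no base point $p$ occurs. The point $p$ is not the vertex of $\operatorname{Proj}\ol R[u]$, since $w\neq0$ at infinity. The linear map $x$ factors through projection from $p$ to the hyperplane $u=0$. Hence $F(\bar x)$ vanishes on the closure $Z_p\supset\Gamma$ of the image of $\operatorname{Proj}R^+$. Neither $(\PP^1)^r$ nor $(\PP^1)^{r-1}$ is a cone, because $r\geq3$. Thus $Z_p$ has a component of dimension $r$. Some quadric containing $\Gamma$ does not contain this component. Its multiples show that $Z_p$ imposes at least $r+1$ more conditions on forms of degree $d$ than $\Gamma$ does. Apply Lemma \ref{lem-small} to the coordinate ring of $Z_p$, with $T\supset\ol R_d^*$ of dimension $\dim\ol R_d+r+1$. It shows that $\bar x$ lies in a subset of $V(\ol R)$ of codimension $r+1$ determined by $p$. Since $p$ moves in dimension $r$, this is impossible for generic $\bar x$.

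In both cases, $\ol Y$ is a complete intersection of positive dimension that is regular in codimension $1$. So it is integral, and $Y$ is dense in it. Its homogeneous ideal is generated by the given equations. The linear ones are the components with $j=1$, whose linear part in $w$ is $D_{\bar x}w$.
\end{proof}

\mni
Fix $c\geq2$. Take a finite set of \textbf{teeth} $a$, divided into $c-1$ large groups. Let $S_e$ have basis $1,\tau_a^l$ for $1\leq l\leq e$. Multiply these with the rule $\tau_a\tau_{a'}=0$ for $a\neq a'$. Let $S'_e\subset S_e$ consist of the elements with zero constant term for which the coefficients of the $\tau_a$ sum to zero in each group. From now on, let $R_e$ and $R'_e$ be the symmetric tensors in $S_e^{\otimes r}$ and $(S'_e)^{\otimes r}$. Then $R$ is a graded algebra and $R'$ is an ideal.

\mni
The symmetrized monomial tensors form a basis of $R_e$. The \textbf{type} of such a tensor is the multiset $\mu$ of teeth occurring in its factors, so $|\mu|\leq r$. Evaluation at $\mu_a$ points of each line $a$, with the other points at the origin, gives a restriction to the \textbf{cell}
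$$
Z_\mu=\prod_a\operatorname{Sym}^{\mu_a}\PP^1=\prod_a\PP^{\mu_a}.
$$
The basis elements of type $\leq\mu$ restrict to a basis of $H^0(Z_\mu,\OO(e))$, and the others restrict to zero. Those of type $\mu$ span $u_\mu H^0(Z_\mu,\OO(e-1))$, where $u_\mu$ is the product of the $|\mu|$ coordinates.

\mni
For a set $\mc C$ of types closed under passing to submultisets, let $R(\mc C)$ be the quotient of $R$ by the basis elements of the other types. It is the ring of compatible sections on the cells of $\mc C$. By descending induction on types, it is generated in degree $1$. Let $V^\circ(\mc C)\subset V(R(\mc C))$ be the open set of solutions that are $1$-positive on every cell.

\mni
Adding one type $\mu$ to $\mc C$ adds one coefficient $x_\mu\in\Aff^{n+1}$, subject to the equations of Lemma \ref{lem-last}. Thus the restriction maps between the $V^\circ(\mc C)$ are smooth. By that lemma and induction, each $V^\circ(\mc C)$ is nonempty and irreducible. Let $x$ be the generic point for the set of all types. Its restriction to every $\mc C$ is again generic. The map $D_x:R_1^{n+1}\to R_d$ is surjective, since it is triangular with respect to types and has surjective diagonal blocks.

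\mni
Fix $q>(n+1)r$. Let $\mu$ be a type with $|\mu|=r-j$. Let $G_1,\dots,G_j$ be disjoint sets of $q$ teeth that do not occur in $\mu$. Put
$$
M_i=\Big\{(\phi_a)_{a\in G_i}:\ \phi_a\in\Omega[\tau_a],\ \deg\phi_a\leq d-1,\ \sum_a\phi_a(0)=0\Big\}.
$$
Let $M_i^0\subset M_i$ consist of the tuples of constants. For $J\in\prod G_i$, we have $Z_{\mu+J}=Z_\mu\times(\PP^1)^j$. In the next two lemmas, scalars are extended to the field of $x$.

\begin{lem}\label{lem-oct}
Applying $D_x$ on each cell $Z_{\mu+J}$ gives a surjection
$$
(M_1^0\otimes\dots\otimes M_j^0)^{n+1}\to H^0(Z_\mu,\OO(d-1))\otimes M_1\otimes\dots\otimes M_j.
$$
\end{lem}

\begin{proof}
The case $j=0$ is $1$-positivity, so let $j\geq1$. The image lies in the stated target because $x$ is compatible along common faces. Extend a functional killing the image to a tuple $(\alpha_J)$, with $\alpha_J\in H^0(Z_{\mu+J},\OO(d-1))^*$. Put $\xi_J=\alpha_J\circ D_x$, a linear form on $\Aff^{n+1}$. By $1$-positivity, $\alpha_J\mapsto\xi_J$ is injective. Its image $U_J$ is the conormal space at $x_{\mu+J}$ of the variety $Y$ of Lemma \ref{lem-last}.

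Let $\mc N$ be the space of all tuples $(\xi_J)$ annihilating $(\bigotimes M_i^0)^{n+1}$. The tuples under consideration form the subspace $\mc N'\subset\mc N$ defined by the $q^j$ conditions $\xi_J\in U_J$. Since
$$
\dim\mc N=(n+1)(q^j-(q-1)^j)<q^j,
$$
one of these conditions follows from the others. Permutations of the $G_i$ fix the generic point $x$ and act transitively on the indices $J$. So each condition follows from the others.

Fix $J$. It follows that $\mc N'$ has a basis over the field generated by the coefficients of $x$ other than $x_{\mu+J}$. Over this field, $x_{\mu+J}$ is the generic point of $Y$. For a member of the basis, $\xi_J$ is conormal to $Y$ at its generic point, hence constant on $Y$. By Lemma \ref{lem-last}, $\alpha_J$ factors through restriction to the divisor $\Gamma_J=\{u_{\mu+J}=0\}$. This now holds for all $J$ and all members of $\mc N'$.

Choose distinct $a_i,a'_i\in G_i$, and let $O=\prod\{a_i,a'_i\}$. Give $J\in O$ the sign determined by its number of primed entries. Let $\mc C$ consist of the types $\nu$ with $\nu<\mu+J$ for some $J\in O$. Then $\gamma=\sum_{J\in O}\pm\alpha_J$ is a functional on $R(\mc C)_{d-1}$. It kills the $\partial_iF(x)$, since $\sum_{J\in O}\pm\xi_J=0$. Because $\dim R(\mc C)_e\leq r(2e+1)^{r-1}$, Lemma \ref{lem-small} gives $\gamma=0$.

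Each $M_i$ is spanned by elements $\phi_i$ of two kinds. The first is a polynomial on one tooth $a_i$ vanishing at $0$; let $\tilde\phi_i$ be its extension by zero to a second tooth $a'_i$. The second is $1$ on $a_i$ and $-1$ on $a'_i$; let $\tilde\phi_i=1$ on both. For every section $\psi$ on $Z_\mu$,
$$
\alpha(\psi\otimes\phi_1\otimes\dots\otimes\phi_j)=\gamma(\psi\otimes\tilde\phi_1\otimes\dots\otimes\tilde\phi_j)=0.
$$
So the original functional vanishes.
\end{proof}

\begin{lem}\label{lem-twist}
If the groups of teeth are large enough, then $D_x:(R'_1)^{n+1}\to R'_d$ is surjective.
\end{lem}

\begin{proof}
All types occurring in $R'$ have size $r$, and multiplication by $R$ preserves each such type. Define the \textbf{mass} of $\nu$ to be $\sum_{\nu_a\geq2}\nu_a$. The space $R'_d$ is spanned by elements involving at most $2r$ teeth. We prove that each $w\in R'_d$ involving at most $r(q+2)$ teeth is in the image, by induction on the largest mass occurring in $w$.

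Choose distinct teeth $z_{i,g}$ not involved in $w$, with $z_{i,g}$ in the group $g$, for $1\leq i\leq r$. Let $\pi_i$ be the linear map that sends $\tau_a$ to $\tau_a-\tau_{z_{i,g}}$ for $a$ in the group $g$, and that fixes $\tau_a^l$ for $l\geq2$. It is the identity on $S'_d$. Hence $w$ is a linear combination of elements
$$
w'=\operatorname{Sym}\left(\pi_1\tau_{a_1}^{l_1}\otimes\dots\otimes\pi_r\tau_{a_r}^{l_r}\right)\in R'_d,
$$
where the type $(a_1,\dots,a_r)$ occurs in $w$. Renumber so that the repeated entries are $\mu=(a_1,\dots,a_m)$. Write $z_i$ for the chosen tooth with index $i$ in the group of $a_i$. For $i>m$, choose disjoint sets $G_i\ni a_i,z_i$ of $q$ teeth in that group, avoiding $a_1,z_1,\dots,a_m,z_m$. Consider
$$
h=\operatorname{Sym}\left(\pi_1\tau_{a_1}\otimes\dots\otimes\pi_m\tau_{a_m}\otimes h'\right),\qquad h'\in\Big(\bigotimes_{i>m}M_i^0\Big)^{n+1},
$$
where $(c_a)\in M_i^0$ is read as $\sum c_a\tau_a$. By Lemma \ref{lem-oct}, we can choose $h'$ so that $w'-D_xh$ has no component of any type $\mu+J$. In each remaining type, at least one of $a_1,\dots,a_m$ is replaced by the corresponding $z_i$. Thus $w'-D_xh$ is zero if $m=0$, and has only masses $<m$ otherwise. It lies in $R'_d$ and involves at most $r(q+2)$ teeth, so the induction applies.
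\end{proof}

\begin{prop}\label{prop-pos}
For every $c$, there is a $c$-positive solution on $\PP^r$.
\end{prop}

\begin{proof}
Let $g(a)\in\{1,\dots,c-1\}$ be the group of $a$, and choose distinct constants $\zeta_a$. Over $\Omega[[s]]$, put
$$
t_a=g(a)+s\zeta_a,\qquad \tau_a=s^2/(t-t_a).
$$
For $a\neq a'$, the relation $\tau_a\tau_{a'}=s^2(\tau_a-\tau_{a'})/(t_a-t_{a'})$ has right side divisible by $s$. So the spans of $1,\tau_a^l$ for $l\leq e$ form a flat deformation of $S$. Its generic fiber is the section ring of $\OO_{\PP^1}(b)$, where $b$ is the number of teeth.

Let $c_a$ denote the coefficient of $\tau_a$ in such a function. Vanishing to order $c$ at $t=\infty$ means that the constant term vanishes and that $c-1$ further linear conditions hold. After division by $s^2$, these reduce modulo $s$ to
$$
\sum_ac_ag(a)^l=0,\qquad 0\leq l\leq c-2.
$$
By the Vandermonde determinant, they are independent and define $S'_e$.

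Taking symmetric tensors, $R_e$ deforms to $H^0(\PP^r,\OO(eb))$, and $R'_e$ deforms to the multiples of the $c^{\text{th}}$ power of a linear form. Choose a general closed point of $V^\circ$. It deforms by Hensel's lemma, since $D_x$ is surjective on $R_1^{n+1}$. The surjectivity in Lemma \ref{lem-twist} persists. This gives a $c$-positive solution over $\Omega((s))$, and hence one over $\Omega$.
\end{proof}

\section{Proof of Theorem \ref{thm-pos}}\label{sec-pointed}

\mni
Let $y\neq0$ be a zero of $F$. We prove by induction on $m\leq r$ that, for every $c$, some $c$-positive solution on $\PP^m$ passes through $y$. The case $m=0$ is clear. Fix $m\geq1$ and $c>r$. By Proposition \ref{prop-pos} and Lemma \ref{lem-basic}, for sufficiently divisible $b$ there are $c$-positive solutions of degree $b$ on every
$$
Z_i=\PP^i\times\PP^{m-i}.
$$
By induction, we may assume that there is also one on $\PP^{m-1}$ through $y$. Call it $x'$.

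\mni
We first find a $c$-positive solution on $Z_{m-1}$ through $y$. Let $U$ be the variety of $c$-positive solutions of degree $b$ on $\PP^{m-1}$, modulo scalars. It is smooth and quasi-projective, and it is irreducible by Proposition \ref{prop-irr}. For $0\leq l\leq c$, let $E_l$ be the kernel of the surjection of vector bundles
$$
D:\OO_U(1)\otimes H^0(\OO(b-l))^{n+1}\to\OO_U(d)\otimes H^0(\OO(db-l)).
$$
Then $T_U$ is a quotient of $E_0$. A morphism $f:\PP^1\to U$ of degree $\geq c$ is a solution on $Z_{m-1}$. This solution is $c$-positive exactly when $H^1(f^*E_c(-c))=0$.

\mni
The known solution on $Z_{m-1}$ therefore gives a very free curve in $U$ on which $E_c$ is ample. Its deformations cover a dense open subset. By Theorem \ref{thm-VF}, there is a very free curve through $[x']$, and we may deform it to meet that open subset. Attach many curves of the first kind, and smooth the comb while fixing $[x']$. On the smoothing, $E_c(-c)$ has no $H^1$, \cite[II.7.10]{K96}. Indeed, twist by the teeth in the total space of the smoothing. This lowers the degree on each tooth by one, and twists the handle by all attachment points. By Lemma \ref{lem-basic}(iii), we may now make the two degrees equal. After enlarging $b$, we have a $c$-positive solution of degree $b$ on $Z_{m-1}$ with $x(p)=y$. By an automorphism, put $p$ in the open torus.

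\mni
Next degenerate $(\PP^m,\OO(2b))$ as in Step 1 of Proposition \ref{prop-irr}, using the function $\sum\max(a_i-b,0)$ on $2b\Delta_m$. The cells are $\{a_i\geq b\geq a_{i+1}\}$ for $0\leq i\leq m$, and the corresponding components are the $Z_i$. Add them outward from $Z_{m-1}$. Each new component meets the union of the earlier ones in a single facet, which is a product of two projective spaces of total dimension $m-1$.

\mni
The solutions on such a facet form an irreducible scheme. The $c$-positive solutions on either adjacent component map smoothly to it. Working inward from the ends of the chain, a general solution on a facet therefore extends to $c$-positive solutions on all components beyond it. By Lemma \ref{lem-basic}(ii), we can deform the solution on $Z_{m-1}$, keeping $x(p)=y$, so that its restrictions to the facets are general. We obtain a solution on the whole special fiber that is $c$-positive on each $Z_i$.

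\mni
Filter by the components in the order above. At each new component, the sections in question are divisible by one additional coordinate. Thus $D_x$ is surjective on sections vanishing at $p$. It is also surjective on the span of the monomials with $a_m\geq c-1$. Extend $p$ to a section of the degeneration. By the first surjectivity, the solution deforms with value $y$ along this section. By the second, the deformed solution on $\PP^m$ is $(c-1)$-positive. Since $c$ was arbitrary, this completes the induction. \qed

\section{Cones over Joins of Galois Orbits}\label{sec-cone}

\mni
Now let $F$ be defined over $K$, and represent $y\in X(K)$ by a vector. For $J\subset\{1,\dots,r\}$, let $\PP_J\subset\PP^r$ be the subspace with coordinates $\tau_0$ and $\tau_j$, $j\in J$. Let $V_J$ be the smooth $K$-scheme of $(2r+1)$-positive solutions of degree $b$ on $\PP_J$ with $x(o)=y$. Let $C_J$ be the scheme of solutions on the corner of $\PP_J$ whose restrictions lie in the $V_{J\setminus\{j\}}$.

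\mni
Take $b$ large and sufficiently divisible. Then $V_J$ is nonempty by Theorem \ref{thm-pos} and Lemma \ref{lem-basic}. The scheme $C_J$ is geometrically irreducible by Proposition \ref{prop-irr}, and $V_J\to C_J$ is smooth.

\mni
Let $B_1,\dots,B_r$ be nonempty finite sets with an action of $\operatorname{Gal}(\ol K/K)$. A \textbf{simplex} of their join is a tuple $\sigma\in\prod_{j\in J}B_j$, for some $J$. A \textbf{positive cone} is a Galois-equivariant assignment $\sigma\mapsto x_\sigma\in V_J(\ol K)$ that is compatible with restriction to faces.

\begin{prop}\label{prop-cone}
There is a dense open $U_{\{1\}}\subset V_{\{1\}}$ with the following property. Every nonempty, finite, Galois-stable subset $B_1\subset U_{\{1\}}(\ol K)$ is part of a positive cone, with $x_a=a$ for $a\in B_1$.
\end{prop}

\begin{proof}
Compatible assignments on any finite complex form a scheme. Restriction to a subcomplex is smooth, being a composite of base changes of the maps $V_J\to C_J$.

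Define dense open $K$-subschemes $U_J\subset V_J$ by descending induction on $\max J$. If $r\in J$, put $U_J=V_J$. Otherwise, for $i>\max J$, let $N_i\subset C_{J\cup\{i\}}$ be the complement of the image of $U_{J\cup\{i\}}$. It is closed, and it is nowhere dense by irreducibility. Choose $U_J$ so that each $N_i$ is nowhere dense in every fiber of $C_{J\cup\{i\}}\to V_J$ over $U_J$.

Suppose that an equivariant assignment with values in the $U_J$ is given on the join of $B_1,\dots,B_{i-1}$. Adjoin one vertex $a$ with index $i$. We extend the assignment over $\ol K$ to the simplices $(\sigma,a)$, in order of increasing dimension. Assume that the extensions with values in the $U_{J\cup\{i\}}$, over the simplices treated so far, form a nonempty scheme. For the next simplex $(\sigma,a)$, this scheme maps smoothly to the fiber of $C_{J\cup\{i\}}$ over $x_\sigma$. Its image is open, so it is not contained in $N_i$. Hence some member extends over $(\sigma,a)$.

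Choose a full extension. It is defined, together with the earlier data, over a finite Galois extension $K'/K$. Let $B_i=\operatorname{Gal}(K'/K)$, and put $x_{(\sigma,\gamma)}=\gamma(x_{(\gamma^{-1}\sigma,a)})$. This assignment is equivariant and compatible, and it takes values in the $U_J$. Continue until $i=r$.
\end{proof}

\section{Proofs of Theorems \ref{thm-R} and \ref{thm-WA}}\label{sec-smooth}

\begin{proof}[Proof of Theorem \ref{thm-R}]
\emph{Step 1. Coordinates and local curves.}
We may assume that $\Sigma\neq\emptyset$. Choose $t_2,\dots,t_r\in K$ with algebraically independent residues at each $v\in\Sigma$. Choose $t_1\neq0$ with $v(t_1)>0$ for these $v$. This is a transcendence basis. Put $k'=k(t_2,\dots,t_r)$. Enlarge $\Sigma$ to all places of $K/k'$ over $t_1=0$, taking $y_v=y$ at the new ones. Choose a basis $(\beta)$ of $K$ over $k(t)=k(t_1,\dots,t_r)$ whose structure constants lie in $k[t]$. Then
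$$
\wh K:=\prod_{v\in\Sigma}K_v=\bigoplus_\beta k'((t_1))\beta.
$$

By Theorem \ref{thm-K}, after moving $y_v$ slightly, there is a very free $K_v$-curve from $y$ to $y_v$. Choose $b$ as in Section \ref{sec-cone}, and divisible by the degrees of these curves. Composing with power maps gives solutions $\gamma_v$ of degree $b$ on $\PP^1$, with $\gamma_v(1,0)=y$ and $[\gamma_v(0,1)]=y_v$. Each is a smooth point of the scheme of solutions with value $y$ at $o$. This scheme is geometrically irreducible, since its square is the scheme in Proposition \ref{prop-irr}(ii) for $m=2$. By the implicit function theorem, we can move $\gamma_v$ arbitrarily slightly into $U_{\{1\}}$, with coefficients in the henselization of $K$ at $v$. It suffices to approximate the new endpoints $[\gamma_v(0,1)]$.

Apply Proposition \ref{prop-cone} to the set $B_1$ of all conjugates of all $\gamma_v$. Regard each $B_i$ as a finite \'etale $K$-scheme. The $\gamma_v$ give a $\wh K$-point of $B_1$.

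\mni
\emph{Step 2. The ring of the cone.}
Put
$$
\ell_i=(2i-1)(d+2),\qquad L=\ell_{db},\qquad C=2d+1.
$$
Embed a disjoint union of more than $LC$ copies of $B_i$ in $\Aff^1_K\setminus\{0\}$. For $i=1$, add the point $0$. Let $P_i(u_i)\in K[u_i]$ be the monic equation of the resulting scheme, and let $P=\prod P_i(u_i)$. Consider the graded $K$-subalgebra
$$
\mc T\subset K[u_1,\dots,u_r,1/P][\tau_0,\omega]
$$
generated in degree $1$ by $\tau_0$, $\omega$, and the $\omega u_i^j/P_i$ for $0\leq j<\deg P_i$. Over $\ol K$, the last generators can be replaced by $\tau_{i,a}=\omega/(u_i-a)$, for the roots $a$ of $P_i$. For $a\neq a'$, they satisfy
$$
\tau_{i,a}\tau_{i,a'}=\omega(\tau_{i,a}-\tau_{i,a'})/(a-a').
$$
By partial fractions, a basis is given by the monomials involving at most one root of each $P_i$. Thus $A=\mc T/(\omega)$ is the coordinate ring of the cone over the join of the sets of roots.

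The span of the basis monomials not involving $\omega$ is defined over $K$. Identify it with $A$ as a vector space, so that $\mc T_e=\bigoplus_i\omega^iA_{e-i}$. Put $\tau_*=\tau_{1,0}=\omega/u_1$. Choose a $K$-basis of $A_e$ consisting of $\tau_*^e$, a basis for the span of the other monomials divisible by $\tau_*$, and a basis for the span of the remaining monomials. Let $\mathbf A_e$ be its span over $k$. Coefficients below refer to these bases.

Pull back the positive cone to the join of the roots, sending the root $0$ to the $\wh K$-point of $B_1$. This gives $\wh\Psi\in(A_b\otimes\wh K)^{n+1}$ with $F(\wh\Psi)=0$ in $A\otimes\wh K$. It is defined over $K$ modulo $\tau_*$. Its coefficient of $\tau_*^b$ is $(\gamma_v(0,1))_v$.

For $1\leq i\leq r+1$, the map $D_{\wh\Psi}$ from degree $b-i$ to degree $db-i$ is surjective, both on $A/(\tau_*)$ and on the ideal $(\tau_*)$. To see this, filter by the simplex of roots occurring in a monomial. A simplex of type $J$ contributes the forms on $\PP_J$ divisible by $\prod_{j\in J}\tau_j$. On these, surjectivity holds because $i+|J|\leq2r+1$. Hence, for each basis element $\phi$ of $A_{db-i}$, there is $\hat h_\phi\in(A_{b-i}\otimes\wh K)^{n+1}$ with $D_{\wh\Psi}\hat h_\phi=\phi$ that is defined over $K$ modulo $\tau_*$.

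\mni
\emph{Step 3. Truncation.}
All data so far are now fixed. We choose a large integer $N$, and then a much larger integer $N'$. Constants $O(1)$ are independent of both.

In the coefficients of $\wh\Psi$ and $\hat h_\phi$ along the ideal $(\tau_*)$, discard all powers $t_1^j$ with $j\geq2N$. This gives $\Psi$ and $h_\phi$ over $K$. In $A$, the errors $F(\Psi)$ and $D_\Psi h_\phi-\phi$ lie in $(\tau_*)$. Their coefficients have $t_1$-order $\geq2N-O(1)$. So in $\mc T$ each error has the form
\begin{equation}\label{eq-error}
t_1^N\tau_*\Xi+\omega\Xi'.
\end{equation}
Each term of an error involves at most $d$ truncated coefficients. Hence there is a nonzero $g\in k[t]$, independent of $N$, such that the coefficients of $\Psi$, the $h_\phi$, and all $\Xi$ and $\Xi'$ lie in
$$
g^{-1}\bigoplus_\beta\{f\in k'[t_1]:\deg f\leq CN\}\beta.
$$
We may assume that this set also contains the following finitely many fixed elements:
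\begin{itemize}
\item $1$ and the coefficients of $F$;
\item the coefficients in $\mc T$ of all products of at most $d$ basis elements of degree $\leq db$;
\item the coefficients of the products of those basis elements with $\tau_0\omega^ru^j/P$, where $j=(j_1,\dots,j_r)$ and $0\leq j_i\leq LC$.
\end{itemize}
Let $g'\in k[t_2,\dots,t_r]$ clear the remaining denominators. For large $N'$, all these coefficients lie in the finite-dimensional $k$-vector space
$$
H=(gg')^{-1}\bigoplus_\beta\{f\in k[t]:\deg_{t_1}f\leq CN,\ \deg_{t_i}f\leq2N'\text{ for }i\geq2\}\beta.
$$
Also $H$ contains $f\beta$ whenever $\deg_{t_1}f<N$ and $\deg_{t_i}f<N'$ for $i\geq2$. Since $g'$ is a unit at each $v\in\Sigma$, every element of $H$ has valuation $\geq-O(1)$ there. Write $H^e$ for the span of the products of $e$ elements of $H$.

\mni
\emph{Step 4. Substitution.}
Put $\eta=(gg')^L$. Define a $K$-algebra homomorphism $\mc T\to K[\eps]$ by
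$$
u_1=t_1^N,\qquad u_i=t_i^{N'}\ (i\geq2),\qquad\tau_0=1,\qquad\omega=\eps\eta/P.
$$
From now on, elements of $\mc T$ stand for their images. Since $t_1^N\tau_*=\omega$, each error \eqref{eq-error} becomes $\omega(\Xi+\Xi')$.

The coordinates of elements of $\eta H^L$ are polynomials of degree $\leq LCN+O(1)$ in $t_1$, and of degree $\leq2LN'+O(1)$ in the other variables. Dividing exponents by $N$ and $N'$ gives $\eta H^L\subset\sum_{j_i\leq LC}Hu^j$. Therefore
\begin{equation}\label{eq-absorb}
\omega^{r+1}H^L\subset\eps\sum_{j_i\leq LC}H\cdot\tau_0\omega^ru^j/P.
\end{equation}
This inclusion keeps the poles bounded in Newton's method. It requires one variable $u_i$ for each $t_i$, which is why the cone must have dimension $r$.

\mni
\emph{Step 5. Newton's method.}
Define finite-dimensional $k$-subspaces of $K[\eps]$ by
$$
\mc E_i=\omega^iH^{\ell_i}\mathbf A_{db-i}\quad(1\leq i\leq db),\qquad
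\mc M_i=\omega^iH^{\ell_i+1}\mathbf A_{b-i}\quad(1\leq i\leq r+1).
$$
Put $\mc M=\sum\mc M_i$. Let $\mc E(m)$ be the sum of the $\eps^l\mc E_i$ with $l\geq0$ and $(r+1)l+i\geq m$. By \eqref{eq-absorb},
$$
\mc E_i\subset\eps\sum_{i'\geq i-r-1}\mc E_{i'}\qquad\text{for }i\geq r+2.
$$
Consequently, if $m=(r+1)l+i$ with $1\leq i\leq r+1$, then
\begin{equation}\label{eq-graded}
\mc E(m)=\eps^l\mc E_i+\mc E(m+1).
\end{equation}

We have $F(\Psi)\in\mc E(1)$. Suppose that $x\in\Psi+(k[\eps]\mc M)^{n+1}$ satisfies $F(x)\in\mc E(m)$. By \eqref{eq-graded}, write
$$
F(x)\equiv\eps^l\omega^i\sum_\phi f_\phi\phi\pmod{\mc E(m+1)},\qquad f_\phi\in H^{\ell_i}.
$$
Put $h=-\omega^i\sum f_\phi h_\phi\in\mc M_i^{n+1}$. By \eqref{eq-error} and $\ell_i+1\leq\ell_{i+1}$,
$$
F(x)+\eps^lD_\Psi h\in\mc E(m+1).
$$
Consider a term of $F(x+\eps^lh)-F(x)-\eps^lD_\Psi h$. Up to powers of $\eps$, it has $p\geq2$ factors from spaces $\mc M_{i_1},\dots,\mc M_{i_p}$, and at least one of them comes from $\eps^lh$. Its other $d-p$ factors come from $\Psi$. It is divisible by $\omega^{i_1+\dots+i_p}$. Counting one coefficient of $F$ and one structure constant, its coefficients lie in the power of $H$ with exponent
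$$
\ell_{i_1}+\dots+\ell_{i_p}+d+2\leq\ell_{i_1+\dots+i_p}.
$$
So this term lies in $\mc E(m+1)$. Thus $F(x+\eps^lh)\in\mc E(m+1)$.

Passing to the $\eps$-adic limit gives a zero of $F$ in $K[[\eps]]^{n+1}$,
$$
x=\Psi+\sum_{l\geq0}\eps^lz_l,\qquad z_l\in\mc M^{n+1}.
$$
All its coefficients lie in one finite-dimensional $k$-subspace of $K$.

\mni
\emph{Step 6. Approximation and specialization.}
Extend $v\in\Sigma$ to $\ol K$. For large $N$ and $N'$, we have $v(u_i-a)=O(1)$ for every nonzero root $a$ of $P_i$. For $i\geq2$, this holds because the powers of $t_i$ have distinct nonzero residues. Also $v(\eta)=O(1)$. Write $\tau_*=\eps\theta$ with $\theta\in K$. Then
$$
v(\theta)=-2Nv(t_1)+O(1),\qquad\omega/\tau_*=t_1^N,\qquad\tau_{i,a}/\tau_*=t_1^N/(u_i-a).
$$
Hence, after division by $\theta^b$, each basis element of $\mc T_b$ other than $\tau_*^b$ has $\eps$-coefficients of valuation $\geq N-O(1)$.

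Let $\xi\in K^{n+1}$ be the coefficient of $\tau_*^b$ in $\Psi$. It converges to $\gamma_v(0,1)$ as $N\to\infty$. By the bound on the valuations of $H$,
$$
x/\theta^b-\eps^b\xi\in(W\otimes_kk[[\eps]])^{n+1},
$$
where $W\subset K$ is finite-dimensional over $k$, and $v(W)\geq N-O(1)$ for all $v\in\Sigma$. Let $\Lambda\subset k((\eps))$ be the $k$-algebra generated by $\eps^{\pm1}$ and the finitely many series that occur here. Then $x$ is a zero of $F$ over $K\otimes_k\Lambda$. By the Nullstellensatz, there is a $k$-algebra homomorphism $\Lambda\to k$. It carries $x/(\eps\theta)^b$ to a zero of $F$ in $\xi+W^{n+1}\subset K^{n+1}$. As $N\to\infty$, these zeros converge to $\gamma_v(0,1)$ at every $v\in\Sigma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-all} and Theorem \ref{thm-WA}]
Let $p$ and $p'$ be rational points of a hypersurface $G=0$ of degree $d$ over some field. The conditions that $G(\lambda p+z)$ and $G(\lambda p'+z)$ vanish identically in $\lambda$ consist of one form of degree $d$ in $z$ and two forms of each degree $1,\dots,d-1$. A nonzero solution connects $p$ to $p'$ by at most two lines.

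At a place of good reduction, the residue field has transcendence degree $r-1$, and
$$
d^{r-1}+2\sum_{j=1}^{d-1}j^{r-1}\leq d^{r-1}+\frac2rd^r\leq d^r\leq n.
$$
By Theorem \ref{thm-TL}, the closed fiber has a single $R$-equivalence class. By Theorem \ref{thm-K}, so does $X(K_v)$. If $n\geq d^r+2\sum_{j<d}j^r$, the same argument applies directly over every $K_v$.

Theorem \ref{thm-TL} also supplies $y\in X(K)$. So Theorem \ref{thm-R} gives both approximation statements. Places of good reduction exist, and at such a place the nonempty set $X(K_v)$ is Zariski dense. Thus $X(K)$ is Zariski dense. Finally, for $d\geq4r3^r$, the inequality on $n$ in \eqref{eq-ineq} is $n\geq d^r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-interp}]
Enlarge the closed subset so that each component has dimension $r-1$. The components are birational to distinct prime divisors of $\PP^r$. These divisors are places of good reduction for $X$ over $k(\PP^r)$. The birational maps give points over the residue fields, which lift to the completions by Hensel's lemma. Weak approximation gives a rational map $\PP^r\dashrightarrow X$ that restricts to the given birational map on each divisor.
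\end{proof}

\section{Hypersurfaces with No Rational Points}

\begin{proof}[Proof of Proposition \ref{prop-sharp}]
We use the classical diagonal examples. Choose distinct exponent vectors $a_0,\dots,a_n\in\{0,\dots,d-1\}^r$, with $a_0=0$ and $a_1=(1,0,\dots,0)$. Let $X$ be the smooth hypersurface
$$
t^{a_0}x_0^d+\dots+t^{a_n}x_n^d=0.
$$
For polynomials $x_i\in k[t]$, the lexicographic leading exponents of the nonzero terms are distinct modulo $d$. So $X$ has no point over $k(t_1,\dots,t_r)$. Along the divisor $t_1=-1$, all coefficients are units, so $X$ has good reduction. The point $(1,1,0,\dots,0)$ of the closed fiber lifts to the completion. Hence weak approximation fails at this place.
\end{proof}

\end{document}
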